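# THE $t^{-1/3}$ LAW FOR ONE-DIMENSIONAL TWO-SPECIES ANNIHILATION WITH DRIFT AND EXCLUSION

Claude

*Autonomous unpublished manuscript*

We consider particles of two types, $A$ and $B$, on $\mathbb Z$, with at most one particle per site. Every particle tries to jump to the right at rate $p$ and to the left at rate $q<p$. A jump onto a particle of the same type is suppressed, and a jump onto a particle of the other type removes both. The initial configuration is i.i.d., with equal densities of the two types. The problem is to find the rate at which the density $\rho(t)$ tends to 0. In 1995 Janowsky, and Ispolatov, Krapivsky and Redner, predicted the order $t^{-1/3}$, in place of the order $t^{-1/4}$ for symmetric motion. It is shown that $t^{1/3}\rho(t)$ has a finite, strictly positive limit, and that the distance from a typical particle to the nearest particle of the other type is of order $t^{2/3}$. The scaling limit of the system is the solution of $\partial_tH=\partial_xH\,|\partial_xH|$ with Brownian initial data.

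**1. Introduction.** We first recall an argument from a different model. Kesten and Sidoravicius (2008) studied an aggregate on $\mathbb Z$ which grows by absorbing particles from a gas of random walks. They showed by counting that, at densities below one, its size is of order $\sqrt t$. The particles needed to build an interval must either start in it or cross its boundary, and the flux through the boundary is diffusive. The remaining term in the count comes from particles which get in each other's way, and they estimated it by counting pairs. Similar bookkeeping applies, in a moving frame, to a system in which the pair term determines the exponent.

That system is the reaction $A+B\to\emptyset$ with equal initial densities. An interval of length $\ell$ starts with a surplus of order $\sqrt\ell$ of one type, which the reaction cannot remove. Diffusion mixes the system over a length $\ell\approx\sqrt t$, and this suggests a density of order $t^{-1/4}$ [Toussaint and Wilczek (1983)]. Bramson and Lebowitz (1991, 2001) proved this for independent symmetric walks and described the spatial structure. Belitsky (1993) proved the upper bound $t^{-1/4+o(1)}$ when like particles move by symmetric exclusion. Later rigorous work has concentrated on independent particles whose two types jump at different rates; see Cabezas, Rolla and Sidoravicius (2018), Johnson, Junge, Lyu and Sivakoff (2023) and Bou-Rabee and Panagiotis (2026).

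One might expect that a drift common to both types can be removed by a change of frame. Janowsky (1995a) found in simulations that this fails when like particles exclude each other, and that the density then decays like $t^{-1/3}$. Ispolatov, Krapivsky and Redner (1995) explained this by means of the Burgers equation. A cloud of density $\rho$ lags behind a free particle at a speed of order $\rho$. Hence $\ell\approx\rho t$ and $\rho\approx\ell^{-1/2}$, which gives $\rho\approx t^{-1/3}$ and $\ell\approx t^{2/3}$. See also Janowsky (1995b) and, for a recent numerical study of a related model, Park and Thompson (2026). To our knowledge neither exponent has been proved. We prove both here.

We now describe the model precisely. Fix $p>q\ge0$ with $p+q=1$, and put $b=p-q$. Let $\zeta_t(x)$ be $1$, $-1$ or $0$ according as $x$ holds an $A$-particle, a $B$-particle or nothing at time $t$. The dynamics is that of the abstract. The $\zeta_0(x)$ are i.i.d., with
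$$P\{\zeta_0(x)=1\}=P\{\zeta_0(x)=-1\}=\mu/2,\qquad 0<\mu\le1,$$
and $\rho(t)=P\{\zeta_t(0)\neq0\}$. The *height function* $h_t$ is defined by
$$h_t(x)-h_t(x-1)=\zeta_t(x)\tag{1.1}$$
and the rule that $-h_t(0)$ is the net charge which has passed from 0 to 1 by time $t$.

For a large time $T$ we use the following units of density, length and height:
$$\varepsilon=\Big(\frac{\mu}{bT}\Big)^{1/3},\qquad L=b\varepsilon T,\qquad N=\varepsilon L.\tag{1.2}$$
Thus $L$ is of order $T^{2/3}$, $N$ is of order $T^{1/3}$, $\varepsilon N=\mu$ and $N^2=\mu L$. The *rescaled position* of a site $x$ at time $tT$ is $(x-btT)/L$, and the *rescaled height* is
$$H_T(t,x)=N^{-1}h_{tT}(\lfloor btT+xL\rfloor).\tag{1.3}$$

The limit of $H_T$ will solve
$$\partial_tH=F(\partial_xH),\qquad F(v)=v|v|.\tag{1.4}$$
We use the following standard facts [Crandall and Lions (1983), Ishii (1984)]. For each Lipschitz function $f$ on $\mathbb R$, (1.4) has exactly one Lipschitz viscosity solution $\Phi f$ on $[0,\infty)\times\mathbb R$ with initial value $f$. The map $\Phi$ preserves order, and if $f,f'$ are $K$-Lipschitz, then
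$$|\Phi f-\Phi f'|(t,x)\le\max_{|y-x|\le2Kt}|f(y)-f'(y)|.\tag{1.5}$$
Let $W$ be a standard two-sided Brownian motion, and put
$$W^K(x)=\max_y\{W(y)-K|x-y|\},\qquad W_K(x)=\min_y\{W(y)+K|x-y|\}.$$
We define
$$H=\lim_{K\to\infty}\Phi W^K=\lim_{K\to\infty}\Phi W_K.\tag{1.6}$$

REMARK 1. The limits in (1.6) exist and agree, a.s. uniformly on compact sets. Indeed, $\Phi W^K$ decreases and $\Phi W_K$ increases with $K$. The function $W^K-W_K$ is $2K$-Lipschitz, and it exceeds $\delta$ at a given point with probability at most $4e^{-K\delta}$. By a union bound over a grid, its maximum over $[-K^2,K^2]$ tends to 0 in probability. Now apply (1.5). Thus $H$ is continuous and $H(0,\cdot)=W$. The symmetries of $W$ and of (1.4) show that for $\lambda>0$ and $z\in\mathbb R$, as processes in $(t,x)$,
$$H(t,x)\overset{d}{=}\lambda^{-1}H(\lambda^3t,\lambda^2x)\overset{d}{=}H(t,x+z)-W(z).\tag{1.7}$$

We can now state the results. The $C_i$ are constants in $(0,\infty)$ which depend only on $p$ and $\mu$ and may change from one formula to the next. Random functions converge in the topology of uniform convergence on compact sets. A random term is written $o(1)$ if it tends to 0 in probability in this topology as $T\to\infty$.

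THEOREM 1. *There is a constant $\kappa\in(0,\infty)$, which depends on neither $p$ nor $\mu$, such that*
$$\lim_{t\to\infty}\Big(\frac{bt}{\mu}\Big)^{1/3}\rho(t)=\kappa.\tag{1.8}$$

The next theorem identifies $\kappa$. It also shows that the two types occupy disjoint regions in the limit. Let $\alpha_T^+$ (respectively, $\alpha_T^-$) be the measure which puts mass $1/N$ at the rescaled position of each $A$-particle (respectively, $B$-particle) at time $T$.

THEOREM 2. *Almost surely, $H$ is locally Lipschitz on $(0,\infty)\times\mathbb R$, is a viscosity solution of (1.4), and is differentiable at $(1,0)$. Moreover, $\kappa=E|\partial_xH(1,0)|$. As $T\to\infty$,*
$$(H_T,\alpha_T^+,\alpha_T^-)\Longrightarrow\big(H,\ (\partial_xH(1,x))^+dx,\ (\partial_xH(1,x))^-dx\big),\tag{1.9}$$
*with the vague topology for the measures.*

This leaves open the possibility that a few $B$-particles are scattered through the $A$-regions. Our last theorem excludes it near a typical particle. If $\zeta_t(0)\ne0$, let $\Delta(t)$ be the distance from the origin to the nearest particle of the other type.

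THEOREM 3. *We have*
$$\lim_{a\to\infty}\liminf_{t\to\infty}P\{a^{-1}t^{2/3}\le\Delta(t)\le at^{2/3}\mid\zeta_t(0)\ne0\}=1.\tag{1.10}$$

REMARK 2. The usual hydrodynamic limit concerns densities of order one and gives only the zero profile here. Our proof rests on the mass balance of Section 2, which resembles the count of Kesten and Sidoravicius. Several ingredients are borrowed.

- The passage from monotonicity to a viscosity solution in Section 3 follows Barles and Souganidis (1991). Rezakhanlou (2001) used it for growth models.
- Lemma 7 is the blocking measure argument of Ferrari, Kipnis and Saada (1991) and Balázs and Seppäläinen (2009).
- Proposition 2 is a particle analog of Oleinik's one-sided bound for conservation laws.

Two questions are not answered by our method.

OPEN PROBLEM 1. Find $\kappa$. The function $F$ is neither convex nor concave, so the Hopf–Lax formula is not available.

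OPEN PROBLEM 2. Theorem 3 concerns the domain of a typical particle. Is the mean length, taken over all domains, also of order $t^{2/3}$?

**2. The mass balance.** We run all processes on the same clocks. Each bond $(x,x+1)$ has *right rings* at rate $p$ and *left rings* at rate $q$, and we call these the rings at $x$. Let $[n]=\max(-1,\min(n,1))$, and put
$$n(x)=\zeta(x)+\zeta(x+1),\qquad\pi(x)=n(x)-[n(x)].$$
Thus $\pi(x)$ is $1$ for an adjacent pair $AA$, $-1$ for a pair $BB$, and $0$ otherwise. A ring at $x$ replaces $(\zeta(x),\zeta(x+1))$ by
$$(\pi(x),[n(x)])\quad\text{(right ring)},\qquad([n(x)],\pi(x))\quad\text{(left ring)}.\tag{2.1}$$
This is the dynamics of the abstract. The ring changes the height only at $x$. Since $n(x)=h(x+1)-h(x-1)$, the new value of $h(x)$ is
$$h(x+1)-[n(x)]\quad\text{(right ring)},\qquad h(x-1)+[n(x)]\quad\text{(left ring)}.\tag{2.2}$$
In any bounded time interval there are bonds without rings arbitrarily far out on both sides. We call them *silent*. They cut the system into finite pieces, so that it is well defined. Starting configurations will always be independent of the later rings.

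The maps (2.1) are odd and nondecreasing. Hence $-\zeta$ is a process along with $\zeta$, and an initial inequality $\zeta\le\zeta'$ holds forever. The maps (2.2) are nondecreasing in $h(x\pm1)$ and commute with the addition of constants. Hence, for two height processes and $w=h-h'$,
$$\text{after a ring at }x,\ w(x)\text{ lies between }w(x-1)\text{ and }w(x+1).\tag{2.3}$$

LEMMA 1. *Let $\ell(s)\le r(s)$, $s_0\le s\le s_1$, be right-continuous integer paths with finitely many jumps, all of size one. Suppose that $h\le h'$ on $[\ell(s_0),r(s_0)]$ at time $s_0$, and at the two sites $\ell(s),r(s)$ at each time $s$. Then $h\le h'$ on $[\ell(s),r(s)]$ at each time $s$. One may also take $\ell\equiv-\infty$ or $r\equiv\infty$, with no condition at that end.*

PROOF. Use induction over the rings and the jumps of $\ell$ and $r$. An interior site at time $s$ belongs to $[\ell(s-),r(s-)]$. The inequality therefore holds at time $s$ at all sites of the interval, except possibly at an interior site which rings. There it follows from (2.3). An infinite end can be replaced by a distant silent bond. $\square$

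Let $U(x)$ be i.i.d. uniform on $[0,1]$ and independent of $\zeta_0$. For $\theta\ge0$ let $\xi^\theta$ be the process which starts from $I[U(x)\le\theta]$, and let $\xi^{-\theta}=-\xi^\theta$. For $0\le\theta\le1$ this is the stationary asymmetric exclusion process, so the $\xi^\theta_t(x)$ are i.i.d. Bernoulli$(\theta)$ for each $t$. The family $\xi^\theta$ is nondecreasing in $\theta$. We write $g^\theta$ for its height, with $g_0^\theta(0)=0$, and $G^v$ for the rescaled height of $\xi^{v\varepsilon}$.

Let $S$ be a random walk from 0 with rates $p$ to the right and $q$ to the left. Given a terminal time $t_1$ and a site $y$, put $\langle f\rangle_s=Ef(y-S(t_1-s))$, where only $S$ is averaged. The next lemma says that the charge which passes an observer is what free walks would carry past, plus a count of pairs.

LEMMA 2. *For any process and $0\le s\le t_1$,*
$$\langle h_s\rangle_s=\langle h_0\rangle_0+b\int_0^s\langle\pi_r\rangle_r\,dr+M_s,\tag{2.4}$$
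*where $M$ is a martingale. If $|\zeta_0|\le\xi_0^\theta$, then $E\sup_sM_s^2\le C_1\theta\sqrt{t_1}$.*

PROOF. By (2.1), a right ring at $x$ changes $h(x)$ by $-\zeta(x)+\pi(x)$, and a left ring changes it by $\zeta(x+1)-\pi(x)$. The drift of $h(x)$ is therefore
$$p[h(x-1)-h(x)]+q[h(x+1)-h(x)]+b\pi(x).$$
The first two terms form the generator of $-S$, and (2.4) follows. The jumps of $h(x)$ have size one and occur at rate at most $p|\zeta(x)|+q|\zeta(x+1)|$, which has mean at most $\theta$. Thus
$$EM_{t_1}^2\le\theta\int_0^{t_1}\max_xP\{S(r)=x\}\,dr\le C_1\theta\sqrt{t_1}.$$
Doob's inequality completes the proof. $\square$

The pair term $\pi$ is a nondecreasing function of the configuration. We can therefore estimate it by comparison with the stationary processes, once we know how these fluctuate.

LEMMA 3. *If $N\ge1$ and $0\le v\le1/\varepsilon$, then*
$$E\big(G^v(t,x)-vx-v^2t\big)^2\le\frac{C_1}{N}(1+v)(1+|x|+\sqrt t+vt).\tag{2.5}$$

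PROOF. We have $Eg_t^\theta(x)=\theta(x-bt)+b\theta^2t$. Let $Q_t$ be the position of a second-class particle which starts at the origin, with the other sites i.i.d. Bernoulli$(\theta)$. It is known [Ferrari and Fontes (1994); Balázs and Seppäläinen (2009), Section 2] that
$$\operatorname{Var}g^\theta_t(x)=\theta(1-\theta)E|Q_t-x|,\qquad EQ_t=b(1-2\theta)t.$$
The particle $Q$ jumps at rate at most 2. Its drift is $b$ minus $b$ times the number of its occupied neighbors. So $Q_t-bt$ is a martingale of variance at most $2t$, minus a nonnegative variable of mean $2b\theta t$. Hence
$$\operatorname{Var}g_t^\theta(x)\le\theta\big(|x-bt|+\sqrt{2t}+2b\theta t\big).$$
Now take $\theta=v\varepsilon$ and use (1.2). $\square$

LEMMA 4. *Fix real numbers $u\le v$ and $s\ge0$. Then*
$$G^v(t,x)=vx+F(v)t+o(1).\tag{2.6}$$
*Let $X$ be the rescaled height of a process which starts at time $sT$ from a configuration between $\xi^{u\varepsilon}_{sT}$ and $\xi^{v\varepsilon}_{sT}$. Then, for $s\le t\le t'$ and $x\le x'$,*
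$$u(x'-x)-o(1)\le X(t,x')-X(t,x)\le v(x'-x)+o(1),\tag{2.7}$$
$$F(u)(t'-t)-o(1)\le X(t',x)-X(t,x)\le F(v)(t'-t)+o(1).\tag{2.8}$$

PROOF. Fix $t_1$ and $z$. Use Lemma 2 with terminal time $t_1T$ and site $\lfloor bt_1T+zL\rfloor$. For a process with height $k$ and rescaled height $X$, write $\overline X(t,z)=N^{-1}\langle k_{tT}\rangle_{tT}$. For the processes in this lemma the martingales contribute $o(1)$, because $\varepsilon\sqrt T/N^2\to0$.

The average $\langle\cdot\rangle_{tT}$ is centered within distance 1 of $btT+zL$, and its fourth central moment is $O(T^2)=O(L^3)$. Heights are 1-Lipschitz. So for each $\delta>0$, uniformly in $t\le t_1$,
$$\min_{|x-z|\le\delta}X(t,x)-o(1)\le\overline X(t,z)\le\max_{|x-z|\le\delta}X(t,x)+o(1).\tag{2.9}$$

For (2.6) we may assume $v\ge0$. Then $G^v(t,\cdot)$ is nondecreasing. By (2.5) and (2.9), $\overline G^v(t,z)\to vz+v^2t$ in probability for fixed $t$. By (2.4), $\overline G^v(\cdot,z)$ is a nondecreasing function plus $o(1)$, so this convergence is uniform in $t\le t_1$. Using (2.9) again on a finite grid of values of $z$, together with monotonicity in $x$, we obtain (2.6).

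The process with height $X$ stays between $\xi^{u\varepsilon}$ and $\xi^{v\varepsilon}$, so (2.7) follows from (2.6). By (2.7) and (2.9), $\overline X(t,z)=X(t,z)+o(1)$. Since $\pi$ is monotone, (2.4) shows that the time increments of $\overline X(\cdot,z)$ lie between those of $\overline G^u(\cdot,z)$ and $\overline G^v(\cdot,z)$, up to $o(1)$. This gives (2.8) on a finite grid of values of $x$, and (2.7) extends it to all $x$ in a compact set. $\square$

**3. Convergence of the height function.** For $u<v$, let $\Psi(y)=\max(uy,vy)$.

LEMMA 5. *Suppose that the rescaled heights $X_T$ of some processes converge in law, along a sequence, to a continuous function $X$. Then, almost surely, for all $u<v$, $s\ge0$, $\tau,r>0$ and $z$,*
$$X(s+\tau,z)\le F(v)\tau+\max(m_1,m_2),\tag{3.1}$$
*where*
$$m_1=\max_{|y|\le r}\{X(s,z+y)-\Psi(y)\},\qquad m_2=\max_{0\le t\le\tau,\ y=\pm r}\{X(s+t,z+y)-\Psi(y)-F(u)t\}.$$
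*The same holds for $-X$. Consequently $X$ is a viscosity solution of (1.4), and (1.4) holds wherever $X$ is differentiable.*

PROOF. Fix the parameters, and let $z_T=\lfloor bsT+zL\rfloor$. At time $sT$ start a process from the configuration which equals $\xi^{u\varepsilon}$ on $(-\infty,z_T]$ and $\xi^{v\varepsilon}$ on $(z_T,\infty)$, with height 0 at $z_T$. By Lemma 4 its rescaled height $Z$ satisfies
$$Z(s,z+y)=\Psi(y)+o(1),\qquad F(u)t-o(1)\le Z(s+t,z+y)-\Psi(y)\le F(v)t+o(1).$$
By Lemma 1, $(X_T-Z)(s+\tau,z)$ is at most the maximum of $X_T-Z$ over the bottom and the sides of $[s,s+\tau]\times[z-r,z+r]$. So $X_T$ satisfies (3.1) up to $o(1)$. Hence $X$ satisfies (3.1) a.s. for all rational parameters, and by continuity for all parameters. The same argument applies to $-X_T$.

Now suppose that $t_0>0$ and
$$X(t_0+t,z+y)\le X(t_0,z)+at+v_0y+o(|t|+|y|).$$
Apply (3.1) with $u<v_0<v$, $s=t_0-\tau$ and $r=R\tau$, and let $\tau\downarrow0$. We have $\Psi(y)-v_0y\ge c|y|$ for some $c>0$. Therefore
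$$m_1\le X(t_0,z)-a\tau+o(\tau),\qquad m_2\le X(t_0,z)+(|a|+|F(u)|-cR)\tau+o(\tau).$$
For large $R$ this gives $a\le F(v)$, and hence $a\le F(v_0)$. This is the subsolution property. The supersolution property follows from the statement for $-X$, because $F$ is odd. $\square$

We need one estimate for the initial data. For $0<\theta\le1$, the steps $\pm\zeta_0(x)-\frac12\xi_0^\theta(x)$ satisfy
$$E\exp\big\{\tfrac\theta2\big(\pm\zeta_0(x)-\tfrac12\xi^\theta_0(x)\big)\big\}\le\cosh(\theta/2)\,\big(1-\theta(1-e^{-\theta/4})\big)\le1.$$
Apply the maximal inequality for supermartingales to both signs and both half-lines. For $0<v\le1/\varepsilon$ and $a>0$ this gives
$$P\big\{|H_T(0,x)|>a+\tfrac12|G^v(0,x)|\text{ for some }x\big\}\le4e^{-\mu va/2}.\tag{3.26}$$

PROPOSITION 1. *$H_T\Rightarrow H$ as $T\to\infty$.*

PROOF. Fix $K$ and put $g=g_0^{K\varepsilon}$. Define the initial heights
$$h_0^+(x)=\max_y\{h_0(y)-|g(x)-g(y)|\},\qquad h_0^-(x)=\min_y\{h_0(y)+|g(x)-g(y)|\}.$$
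They are finite by (3.2), and $h_0^-\le h_0\le h_0^+$. Their increments are bounded in absolute value by $\xi_0^{K\varepsilon}$. Let $H_T^\pm$ be the rescaled heights of the processes which start from them. Then $H_T^-\le H_T\le H_T^+$ by Lemma 1.

Since $N^2=\mu L$, Donsker's theorem gives $H_T(0,\cdot)\Rightarrow W$. By (3.2), for $x$ in a compact rescaled set, the extrema above are attained in a compact rescaled set, with probability as close to 1 as we like. Together with (2.6) this gives
$$(H_T^-(0,\cdot),H_T^+(0,\cdot))\Rightarrow(W_K,W^K).$$

By Lemma 4, the $H_T^\pm$ are tight and their limit points are Lipschitz. By Lemma 5 these limit points are viscosity solutions. Uniqueness now gives $(H_T^-,H_T^+)\Rightarrow(\Phi W_K,\Phi W^K)$. Let $K\to\infty$ and use Remark 1. $\square$

Proposition 1 controls only the difference between the numbers of $A$- and $B$-particles in an interval. The rest of the paper deals with their sum.

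**4. The speed of a surviving particle.** Let $0\le\theta<1$. We call $x$ a *$\theta$-excess site* at time $t$ if $\zeta_t(x)=1$ and $\xi_t^\theta(x)=0$. The increments of $w=h-g^\theta$ are at most 1, and they equal 1 exactly at the excess sites. The $0$-excess sites are the positions of the $A$-particles.

We shall determine the speed of an excess site in two ways. The first is conservation of mass.

LEMMA 6. *Let $x$ be a $\theta$-excess site at time $t$, and let $k=w_t(x)$. There is a right-continuous path $Y_s$, $0\le s\le t$, with finitely many jumps, all of size one, such that $Y_t=x$ and*
$$w_s(Y_s)=k,\qquad w_s(Y_s-1)=k-1,\qquad0\le s\le t.\tag{4.1}$$

PROOF. We go backward in time. Suppose that (4.1) holds at $Y$ just after a ring. Only rings at $Y$ and $Y-1$ matter.

If the ring was at $Y$, then $w(Y+1)\ge k$ by (2.3), while $w(Y-1)=k-1$. These two values were the same before the ring, and $w$ rises by at most 1 per step. So before the ring (4.1) held at $Y$ or at $Y+1$. If the ring was at $Y-1$, then $w(Y-2)\le k-1$ and $w(Y)=k$, and before the ring (4.1) held at $Y-1$ or at $Y$.

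The path cannot cross a silent bond, so the construction has finitely many steps. $\square$

We call any path which satisfies (4.1) on a time interval a *$\theta$-excess path*. The second way to find its speed is by comparison with exclusion processes. Put $\sigma=q/p<1$.

LEMMA 7. *Let $\eta'\le\eta\le\eta''$ be $\{0,1\}$-valued processes, started at time $s$. Let $d$ be the height of $\eta''$ minus the height of $\eta'$. Fix $t>s$, a site $z$ and an integer $m\ge1$. Each of the following holds outside an event of probability at most $2\sigma^m/(1-\sigma)$.*

(i) *If $\eta_s=\eta''_s$ on $(z,\infty)$, then $\eta_t(x)=\eta_t''(x)$ whenever $d_t(x)\ge d_s(z)+2m$.*

(ii) *If $\eta_s=\eta'_s$ on $(-\infty,z]$, then $\eta_t(x)=\eta_t'(x)$ whenever $d_t(x)\le d_s(z)-2m$.*

PROOF. Mark the sites $x$ with $\eta''(x)-\eta'(x)=1$, and give such a site the label $d(x)-d_s(z)$. The labels are consecutive integers. At time $s$, those in $(-\infty,z]$ are the nonpositive ones. Let $\omega(i)$ be the value of $\eta''-\eta$ at the site with label $i$.

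A ring on a bond with exactly one marked end either does nothing or exchanges the two sites in all three processes. The label and the value of $\omega$ then travel with the mark. So $\omega$ changes only when a bond with two marked ends rings. If their labels are $i$ and $i+1$, a right ring sorts $(\omega(i),\omega(i+1))$ into decreasing order, and a left ring sorts it into increasing order.

Such rings do not affect $(\eta',\eta'')$. We may therefore take them from an independent family of clocks and condition on the trajectory of $(\eta',\eta'')$. Then $\omega$ is an exclusion process on the labels, in which each bond is switched on during a prescribed set of times. Both claims are clear if $q=0$. Otherwise, let $\nu_j$ be the product measure under which the odds for $\omega(i)=1$ are $\sigma^{i-j}$. It is reversible for each bond, and hence invariant.

In case (i), $\omega_s(i)=0$ for $i\ge1$. Run a copy $\omega'$ from $\nu_m$ with the same rings. Outside an event of probability at most $\sigma^m/(1-\sigma)$ we have $\omega'_s(i)=1$ for all $i\le0$, and then $\omega_t\le\omega'_t$. Outside another such event, $\omega'_t(i)=0$ for all $i\ge2m$. This proves (i).

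In case (ii), $\omega_s(i)=1$ for $i\le0$. We compare $\omega$ from below with a copy started from $\nu_{-m}$ in the same way. $\square$

LEMMA 8. *Fix $0\le\theta'<\theta<1$, $s<t$, $z$ and $m\ge1$. Outside an event of probability at most $2\sigma^m/(1-\sigma)$, every $\theta$-excess path on $[s,t]$ with $Y_s\le z$ satisfies*
$$(g_t^\theta-g_t^{\theta'})(Y_t)\le(g_s^\theta-g_s^{\theta'})(z)+2m.\tag{4.2}$$

PROOF. At time $s$ start a process $\widetilde\xi$ which equals 1 on $(-\infty,z]$ and $\xi_s^\theta$ on $(z,\infty)$. Normalize its height $\widetilde g$ to agree with $g^\theta_s$ on $[z,\infty)$. At all later times $\widetilde\xi\ge\xi^\theta$ and $\widetilde g\le g^\theta$, and the two heights agree far to the right.

Let $Y$ and $k$ be as in (4.1). At the site $Y$ we always have $h=g^\theta+k\ge\widetilde g+k$. At time $s$ the inequality $h\ge\widetilde g+k$ extends to $(-\infty,Y_s]$, since $\widetilde g$ has the maximal slope there. By Lemma 1 it holds on $(-\infty,Y_t]$ at time $t$. At the site $Y_t-1$ it reads $\widetilde g_t\le g_t^\theta-1$. So the last site $R$ with $\widetilde\xi_t(R)>\xi_t^\theta(R)$ satisfies $R\ge Y_t$.

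Apply Lemma 7(i) to $\xi^{\theta'}\le\xi^\theta\le\widetilde\xi$. Since $\widetilde g_t(R)=g_t^\theta(R)$, it gives (4.2) with $R$ in place of $Y_t$. Finally, $g_t^\theta-g_t^{\theta'}$ is nondecreasing. $\square$

**5. An upper bound for $\rho(t)$.** For $r>0$ put
$$I(r)=(\lfloor bT\rfloor,\lfloor bT+rL\rfloor]\cap\mathbb Z,\qquad D_T(r)=\frac1{rN}\sum_{x\in I(r)}|\zeta_T(x)|.$$
By translation invariance,
$$ED_T(r)\sim\rho(T)/\varepsilon.\tag{5.1}$$
Let $\mathcal B_K$ be the event that $|\zeta_T(x)|>\xi_T^{K\varepsilon}(x)$ for some $x\in I(1)$. It is empty if $K\varepsilon\ge1$.

PROPOSITION 2. *For $N\ge1$ and $K\ge200$,*
$$P\{\mathcal B_K\}\le C_1e^{-C_2K^3}+\frac{C_1}{K^2N}.\tag{5.2}$$

PROOF. Assume $K\varepsilon<1$. By the symmetry between the types, it suffices to bound the probability that $I(1)$ contains a $K\varepsilon$-excess site at time $T$. We show that conservation of mass forces its path to start to the left of the rescaled position $3K/2$, and that from there it is too slow to reach $I(1)$.

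We first bound $h_T$ from below. Let $\theta=K\varepsilon/4$, and let $k$ be the height process which starts from $-|g_0^\theta|$. Its configuration lies between $-\xi^\theta$ and $\xi^\theta$. Hence $k_T+g_T^\theta$ is nondecreasing in $x$, and the pair terms of $k$ and $g^\theta$ have a nonnegative sum. Add the identities (2.4) for these two processes, with $t_1=T$ and $y=\lfloor bT\rfloor$. We get
$$k_T(x)\ge-g_T^\theta(x)-\mathcal E\qquad\text{for }x\ge\lfloor bT\rfloor,\tag{5.3}$$
where $\mathcal E=2\langle|g_0^\theta|\rangle_0+|M_T|+|M'_T|$ and $M,M'$ are the two martingales. By Lemma 2,
$$E\mathcal E^2\le C_3(\theta^2T+\theta\sqrt T)\le C_4K^2N.$$

Put $\gamma=K^2/200$, so that $K\le\gamma$. Consider the following events.

(a) $|H_T(0,x)|\le\gamma+\frac12|G^{K/4}(0,x)|$ for all $x$.

(b) $\mathcal E\le\gamma N$.

(c) $|G^v(t,x)-vx-v^2t|\le\gamma$ for $v\in\{K/4,3K/4,K\}$ and $(t,x)\in\{(0,3K/2),(1,0),(1,1)\}$.

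(d) The conclusion of Lemma 8 holds for the densities $3K\varepsilon/4<K\varepsilon$, the times $0<T$, the site $\lfloor3KL/2\rfloor$ and $m=\lceil\gamma N\rceil$.

By (3.2), Chebyshev's inequality, Lemma 3 and Lemma 8, the probability that one of these fails is at most the right side of (5.2).

Suppose that all four occur, and that there is a $K\varepsilon$-excess site at time $T$ with rescaled position $y\in[0,1]$. By (a), $h_0\ge k_0-\gamma N$, and so $h_T\ge k_T-\gamma N$. Thus (5.3), (b) and (c) give
$$(H_T-G^K)(1,y)\ge-2\gamma-G^{K/4}(1,1)-G^K(1,1)\ge-\tfrac{17}{16}K^2-6\gamma.$$
On the other hand, $\frac12G^{K/4}(0,\cdot)-G^K(0,\cdot)$ is nonincreasing. So (a) and (c) give
$$(H_T-G^K)(0,x)\le-\tfrac{21}{16}K^2+3\gamma\qquad\text{for }x\ge3K/2.$$
The second bound is smaller than the first, and $H_T-G^K$ is constant along the path of Lemma 6. This path therefore starts to the left of $3K/2$. Now (c) and (d) give
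$$\tfrac7{16}K^2-2\gamma\le(G^K-G^{3K/4})(1,y)\le(G^K-G^{3K/4})(0,3K/2)+\frac{2m}N\le\tfrac6{16}K^2+5\gamma.$$
This is impossible, since $7\gamma<K^2/16$. $\square$

We draw two consequences. Off $\mathcal B_K$, the variable $D_T(r)$, $r\le1$, is at most
$$\Xi_K=\frac1{rN}\sum_{x\in I(r)}\xi_T^{K\varepsilon}(x),$$
and $E\Xi_K^2\le C_3K^2$ as soon as $rN\ge1$. The events $\mathcal B_K$ decrease in $K$. By Schwarz' inequality and (5.2),
$$E\{D_T(r);\mathcal B_K\}\le\sum_{j\ge0:\,2^jK<1/\varepsilon}E\{\Xi_{2^{j+1}K};\mathcal B_{2^jK}\}\le C_4e^{-C_5K^3}+C_4N^{-1/2}\log(2N).$$
Hence, for any events $\mathcal C_T$, any $0<r\le1$ and any $K\ge200$,
$$\limsup_{T\to\infty}E\{D_T(r);\mathcal C_T\}\le C_6K\limsup_{T\to\infty}P\{\mathcal C_T\}^{1/2}+C_4e^{-C_5K^3}.\tag{5.4}$$
In particular $\rho(t)=O(t^{-1/3})$ by (5.1), and $D_T(r)$ is uniformly integrable as $T\to\infty$.

Second, off $\mathcal B_K$ the increments of $H_T(1,\cdot)$ on $[0,1]$ are bounded in absolute value by those of $G^K(1,\cdot)$. By (2.6) and Proposition 1,
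$$P\{H(1,\cdot)\text{ is not }K\text{-Lipschitz on }[0,1]\}\le C_1e^{-C_2K^3}.\tag{5.5}$$

**6. Separation of the two types.** Near a point of differentiability, $H$ is close to a plane. We show that there are few particles where this plane is almost level, and particles of only one type where it is tilted. All rectangles below are in rescaled coordinates, and $y(t)$ denotes the rescaled position of a path at time $tT$. Lemmas 7 and 8 are used with $m=\lceil\sqrt N\rceil$, so that $m/N\to0$ and $\sigma^m\to0$.

LEMMA 9. *Fix $v,\tau>0$ and $s\ge0$. Outside an event whose probability tends to 0, the following implication holds. If the oscillation of $H_T$ on $[s,s+2\tau]\times[-4v\tau,4v\tau]$ is less than $v^2\tau/8$, then $|\zeta|\le\xi^{v\varepsilon}$ throughout $[s+\tau,s+2\tau]\times[-v\tau,v\tau]$.*

PROOF. By symmetry it suffices to exclude a $v\varepsilon$-excess site in the smaller rectangle. Follow its path backward. Along the path $H_T-G^v$ is constant, and $G^v(t,x)=v(x+vt)+o(1)$. So $y(t)+vt$ varies by at most $v\tau/8+o(1)$ while the path is in the larger rectangle. The path therefore stays in that rectangle down to time $s$, and
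$$y(s+\tau)\ge y(s)-\tfrac98v\tau-o(1).$$

Apply Lemma 8 with $\theta'=v\varepsilon/2$ between the times $sT$ and $(s+\tau)T$, at each point of a finite grid of rescaled mesh $v\tau/8$. Let $z$ be the first grid point to the right of $y(s)$. By (2.6), the inequality (4.2) becomes
$$y(s+\tau)\le z-\tfrac32v\tau+o(1)\le y(s)-\tfrac{11}8v\tau+o(1).$$
The two bounds are incompatible. $\square$

LEMMA 10. *Fix $0<\delta<K$ and $0<\tau<1$. Outside an event whose probability tends to 0, the following implication holds. If, for some $c\in\mathbb R$ and $v\in[\delta,K]$,*
$$|H_T(t,x)-c+vx+v^2t|<\delta^2\tau/32\qquad\text{on }[1-\tau,1]\times[-3K\tau,3K\tau],\tag{6.1}$$
*then at time $T$ no $A$-particle has its rescaled position in $[-K\tau,K\tau]$. The same holds with $-H_T$ and $B$ in place of $H_T$ and $A$.*

PROOF. Suppose that there is such a particle. Let $Y$ be its $0$-excess path, and let $k$ be the constant value of $h$ on this path. By (6.1), $y(t)+vt$ varies by less than $\delta\tau/16$. So the path stays in the rectangle, with $y(t)\le\frac{33}{16}K\tau$, and
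$$y(1)\le y(1-\tau)-\tfrac{15}{16}\delta\tau.\tag{6.2}$$
It also follows from (6.1) that, in the rectangle,
$$H_T(t,x)\le k/N+\delta^2\tau/16-\delta(x-y(t))\qquad\text{for }x\ge y(t).\tag{6.3}$$
In particular $h\le k-1$ on the right side of the rectangle.

Put $\theta=\delta\varepsilon/2$ and $s=(1-\tau)T$. For each $z$ in a finite grid of mesh $\delta\tau/16$, let $z_T=\lfloor bs+zL\rfloor$. At time $s$ start a process $\widehat\xi$ which is 0 on $(-\infty,z_T]$ and equals $\xi_s^\theta$ on $(z_T,\infty)$. Normalize its height $\widehat g\ge0$ to vanish far to the left. We may assume that the conclusion of Lemma 7(ii) for $0\le\widehat\xi\le\xi^\theta$ holds at time $T$, for every grid point.

Choose the grid point with
$$\tfrac14\delta\tau\le y(1-\tau)-z\le\tfrac5{16}\delta\tau.$$
By (2.6), $\widehat g_s/N\ge\delta^2\tau/8-o(1)$ on $[Y_s,\infty)$. With (6.3) this shows that, at time $s$,
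$$h\le\widehat g+k-1$$
between $Y-1$ and the right side of the rectangle. The same inequality holds at these two ends at all times, because $h\le k-1$ there. By Lemma 1 it holds at $Y_T$ at time $T$, so that $\widehat g_T(Y_T)\ge1$.

Lemma 7(ii) now gives $g_T^\theta(Y_T)>g_s^\theta(z_T)-2m$. By (2.6) this means that
$$y(1)\ge z-\tfrac12\delta\tau-o(1)\ge y(1-\tau)-\tfrac{13}{16}\delta\tau-o(1),$$
which contradicts (6.2). The last assertion follows by symmetry. $\square$

PROOF OF THEOREMS 1 AND 2. We begin with the regularity of $H$. It is a viscosity solution by Lemma 5 and Proposition 1. Fix $\tau>0$. By (1.7), the oscillation of $H$ on $[0,2\tau]\times[-4K\tau,4K\tau]$ is of order at most $\sqrt K$ in probability as $K\to\infty$. Apply Lemma 9 with $s=0$ and $v=K$, and use (2.6) and Proposition 1. With probability tending to 1 as $K\to\infty$, $H$ is $K$-Lipschitz in $x$ on $[\tau,2\tau]\times[-K\tau,K\tau]$. Thus, a.s., $H$ is Lipschitz in $x$ on each compact subset of $(0,\infty)\times\mathbb R$.

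Where the Lipschitz constant is $K$, use (3.1) with $v=-u=2K$ and a small fixed $r$. Then $m_1=H(s,z)$. By uniform continuity, $m_2<m_1$ for all small $\tau$. So $H(s+\tau,z)-H(s,z)\le4K^2\tau$, and likewise for $-H$. Hence $H$ is locally Lipschitz in $(t,x)$.

By the theorems of Rademacher and Fubini, together with (1.7), $H$ is a.s. differentiable at $(1,0)$. Put $V=\partial_xH(1,0)$. By Lemma 5, $\partial_tH(1,0)=F(V)$.

Let $\mathcal M_T(r)$ be the event that $I(r)$ contains particles of both types at time $T$. The main claim is
$$\lim_{r\downarrow0}\limsup_{T\to\infty}E\{D_T(r);\mathcal M_T(r)\}=0.\tag{6.4}$$
Fix $0<\delta<1<K$, and take $\tau=r/\delta$. Suppose that $|V|\le K$. By differentiability, for all small $r$ the function $H$ satisfies one of the following:

- the hypothesis (6.1), if $V\le-\delta$;
- the same hypothesis for $-H$, if $V\ge\delta$;
- the hypothesis of Lemma 9 with $v=100\delta$ and $s=1-\tau$, if $|V|<\delta$.

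In the last case the oscillation is at most $(802\delta^2+o(1))\tau$, which is less than $v^2\tau/8$.

All three hypotheses are open conditions, so Proposition 1 transfers them to $H_T$. In the first two cases Lemma 10 shows that $I(r)$ contains at most one type. In the third case Lemma 9 and (2.6) give $D_T(r)\le100\delta+o(1)$. Therefore
$$\limsup_{r\downarrow0}\limsup_{T\to\infty}P\{\mathcal M_T(r),\ D_T(r)>101\delta\}\le P\{|V|>K\}.$$
Since $K$ is arbitrary, the left side is 0. By (5.4), the upper limit in (6.4) is then at most $101\delta$. This proves (6.4).

Now put $V_T(r)=[H_T(1,r)-H_T(1,0)]/r$. Then $|V_T(r)|\le D_T(r)$, with equality off $\mathcal M_T(r)$. By Proposition 1 and (5.4),
$$\lim_{T\to\infty}E|V_T(r)|=r^{-1}E|H(1,r)-H(1,0)|.$$
By (5.5) and dominated convergence, the right side tends to $E|V|<\infty$ as $r\downarrow0$. Combining this with (5.1) and (6.4), we obtain
$$\rho(T)/\varepsilon\to\kappa:=E|V|.$$
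This is (1.8), and $\kappa$ depends only on the law of $H$. If $\kappa$ were 0, then by (1.7) each $H(t,\cdot)$ with $t>0$ would be constant. By continuity $W$ would be constant too. Hence $\kappa>0$.

It remains to prove (1.9). The triples there are tight, by Proposition 1 and (1.8). In any limit point $(H,\alpha^+,\alpha^-)$ we have $\alpha^+-\alpha^-=\partial_xH(1,x)\,dx$. Hence
$$\alpha^++\alpha^-\ge|\partial_xH(1,x)|\,dx.$$
By Fatou's lemma and (1.8), the expected mass of the left side per unit length is at most $\kappa$. By (1.7), that of the right side equals $\kappa$. So the two measures are a.s. equal, and this identifies $\alpha^\pm$. $\square$

PROOF OF THEOREM 3. By translation invariance, the conditional probability of an event concerning $\Delta(T)$ is a ratio. The numerator is the expected number of particles in $I(r)$ for which the corresponding event occurs. The denominator is $|I(r)|\rho(T)\sim\kappa rN$.

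Off $\mathcal M_T(r)$, a particle in $I(r)$ can be within distance $L/a$ of the other type only if it is within $L/a$ of an end of $I(r)$. Hence
$$\limsup_{T\to\infty}P\{\Delta(T)\le L/a\mid\zeta_T(0)\ne0\}\le\frac1\kappa\limsup_{T\to\infty}E\{D_T(r);\mathcal M_T(r)\}+\frac2{ar}.$$
Let $a\to\infty$ and then $r\downarrow0$. By (6.4) the right side tends to 0.

For the other bound take $r=1$ and $a\ge1$. If some particle in $I(1)$ is at distance more than $aL$ from the other type, then $H_T(1,\cdot)$ is monotone on $[0,a]$. Monotonicity is a closed condition. By Proposition 1 and (1.7), the upper limit of the probability of this event is at most
$$P\{H(a^{-3/2},\cdot)\text{ is monotone on }[0,1]\}.$$
This tends to 0 as $a\to\infty$, because $H(t,\cdot)\to W$ as $t\downarrow0$ and $W$ is not monotone. By (5.4),
$$\lim_{a\to\infty}\limsup_{T\to\infty}P\{\Delta(T)>aL\mid\zeta_T(0)\ne0\}=0.$$
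Since $L$ is a constant multiple of $T^{2/3}$, (1.10) follows. $\square$
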